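\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cX{\mathcal{X}}
\newcommand\dist{\operatorname{dist}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dv{\operatorname{div}}
\newcommand\Lip{\operatorname{Lip}}

\begin{document}

\title[Nondifferentiability sets of Lipschitz mappings]
{On the nondifferentiability sets of Lipschitz mappings
and Lipschitz images of sets of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a subset of $\bR^{d}$ is the set of points of
nondifferentiability of a Lipschitz mapping of $\bR^{d}$ into itself
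if and only if it is a $G_{\delta\sigma}$ set of measure zero.
For $d=1$ this is Zahorski's theorem. We also prove that every set of
positive measure in $\bR^{d}$ has a cube as a Lipschitz image, which
answers a question of Laczkovich, and we find bi-Lipschitz solutions of
the prescribed Jacobian inequality in every dimension. All three results
come from Poisson's equation cut off by a fully nonlinear operator.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec.intro}

This article is about Lipschitz mappings $f:\bR^{d}\to\bR^{m}$ and the sets
$$
\Sigma(f)=\{x\in\bR^{d}: f\text{ is not differentiable at }x\}.
$$
Rademacher's theorem says that $|\Sigma(f)|=0$, where $|\cdot|$ is
Lebesgue measure. We ask which sets are of the form $\Sigma(f)$.

We write $Df$ for the Jacobian matrix, $\Lip f$ for the Lipschitz
constant, $\|M\|$ for the operator norm of a matrix $M$, and $M^{*}$ for
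its transpose. The eigenvalues of a symmetric $d\times d$ matrix are
$\lambda_{1}(M)\leq\dots\leq\lambda_{d}(M)$. We put $Q=[0,1]^{d}$, and
``periodic'' always means $\bZ^{d}$-periodic. A $G_{\delta\sigma}$ set is
a countable union of countable intersections of open sets.

The central result is the following.

\begin{theorem}
\label{th.main}
Let $m\geq d\geq1$ and $E\subset\bR^{d}$. There is a Lipschitz mapping
$f:\bR^{d}\to\bR^{m}$ with $\Sigma(f)=E$ if and only if $E$ is a
$G_{\delta\sigma}$ set and $|E|=0$.
\end{theorem}

\begin{remark}
The condition $m\geq d$ cannot be dropped. By Preiss and Speight
\cite{PS}, and earlier by Preiss \cite{Pr} for $m=1$, if $m<d$ then some
null set contains a point of differentiability of every Lipschitz
mapping $\bR^{d}\to\bR^{m}$. Such a set lies in a $G_{\delta}$ null set.
\end{remark}

For $d=1$ Theorem \ref{th.main} is due to Zahorski \cite{Za}; see also
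\cite{FP}. For $d\geq2$ the earlier work concerns the weaker requirement
$\Sigma(f)\supset E$. Alberti, Cs\"ornyei, and Preiss
\cite{ACP05,ACP10} showed that it can be met for every null set in the
plane. Their argument rests on a covering theorem of Erd\H os--Szekeres
type, which is two-dimensional. Cs\"ornyei and Jones announced the same
conclusion for all $d$ in 2011; we do not know of a published proof.
De Philippis and Rindler \cite{DR}, using the work of Alberti and
Marchese \cite{AM}, proved that for every singular measure some Lipschitz
function is nondifferentiable almost everywhere with respect to that
measure. These results do not prescribe $\Sigma(f)$ exactly. As far as we
know, Theorem \ref{th.main} is new for every $d\geq2$. Its proof uses none
of the results just mentioned.

The same method settles two other problems that were previously solved in
the plane. Laczkovich \cite{La} asked whether every set of positive
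measure in $\bR^{d}$ can be mapped by a Lipschitz mapping onto a set with
interior points, or, equivalently, onto a cube. For $d=2$ this was proved
by Preiss. Another proof is due to Matou\v sek \cite{Ma}, and Jones
observed that the planar case also follows from a theorem of Uy \cite{Uy}.
The case $d\geq3$ is stated as open in \cite{ACP05,ACP10,KMZ}.

\begin{theorem}
\label{th.cube}
Let $d\geq1$.

(i) There is a constant $c=c(d)>0$ such that, for every measurable
$E\subset\bR^{d}$ with $0<|E|<\infty$, there is a mapping
$T:\bR^{d}\to\bR^{d}$ with $\Lip T\leq1$ for which $T(E)$ is a cube of
volume at least $c|E|$.

(ii) For every $\eta>0$ there is $\mu=\mu(\eta,d)>0$ such that, for every
measurable $E\subset Q$ with $|E|>1-\mu$, there is a mapping
$T:\bR^{d}\to Q$ with $\Lip T\leq1+\eta$ and $T(E)=Q$.
\end{theorem}

The equation $\det D\phi=f$ may have no bi-Lipschitz solution even when
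$f$ is positive and continuous (Burago and Kleiner \cite{BK}, McMullen
\cite{Mc}). Fischer and Kneuss \cite{FK} solved the corresponding
inequality for $d=2$ by means of the planar covering theorem. We remove
the restriction on the dimension.

\begin{theorem}
\label{th.jac}
Let $d\geq2$ and let $\Omega\subset\bR^{d}$ be a bounded connected open
set with smooth boundary. Let $f\in L_{\infty}(\Omega)$ satisfy $f\geq0$
and $\int_{\Omega}f\,dx<|\Omega|$. Then there is a bi-Lipschitz
homeomorphism $\phi$ of $\bar\Omega$ onto itself such that $\phi(x)=x$ on
$\partial\Omega$ and $\det D\phi\geq f$ in $\Omega$ (a.e.).
\end{theorem}

All three theorems are derived from the next one.

\begin{theorem}
\label{th.cut}
For every $\varepsilon\in(0,1)$ there is $\mu=\mu(\varepsilon,d)\in(0,1)$
with the following property. If $A\subset\bR^{d}$ is measurable and
periodic and $|A\cap Q|\leq\mu$, then there is a periodic
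$u\in C^{1,1}(\bR^{d})$ such that $|u|\leq\varepsilon$,
$|Du|\leq\varepsilon$, and
\begin{equation}
\label{1.1}
-\varepsilon I\leq D^{2}u\leq(1+\varepsilon)I\quad\text{in }\bR^{d}
\text{ (a.e.)},\qquad
\Delta u\geq1-\varepsilon\quad\text{in }A\text{ (a.e.)}.
\end{equation}
\end{theorem}

The obvious candidate, the solution of $\Delta u-u=1_{A}$, has in general
unbounded second derivatives. The way around this is an idea of Krylov
\cite{Kr}. He showed that a uniformly elliptic equation $H[v]=0$ with
merely measurable dependence on $x$ acquires solutions with locally
bounded second derivatives once it is replaced by
$\max(H[v],P[v]-K)=0$ or by $\min(H[v],-P[-v]+K)=0$. Here $P$ is a suitable
convex operator independent of $x$. The reason is that only $P$ acts where
the second derivatives are large, and there the second differences obey
the maximum principle.

We apply this device to Poisson's equation, in the form
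\begin{equation}
\label{1.2}
\min\big(\Delta u-f,\ \lambda_{1}(D^{2}u)+\kappa\Delta u\big)=u,
\end{equation}
where $f$ approximates $1_{A}$ and $\kappa>0$ is small. The cut-off turns
Poisson's equation into an inequality, and an inequality is all that we
need. The constants in \cite{Kr} depend on the ellipticity. For
\eqref{1.2} Krylov's argument gives an upper bound for $D^{2}u$ that tends
to $1$ as $\kappa$ and $\sup|u|$ tend to zero, while the cut-off itself
makes $u$ almost convex. Estimates of a dual kind, for positive matrix
fields with controlled divergence, can be found in \cite{Se} and
\cite{GRS}.

Two more ingredients are needed for Theorem \ref{th.main}. A matrix
inequality (Lemma \ref{lem.matrix}) lets us make infinitely many
perturbations of a fixed size while the Lipschitz constant stays bounded.
A fixed point argument (Section \ref{sec.fixed}) makes each perturbation
differentiable at \emph{every} point. The use of nested open sets and the
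passage from $G_{\delta}$ to $G_{\delta\sigma}$ sets follow the
one-dimensional pattern of \cite{Za,FP}.

In Section \ref{sec.gdelta} we reduce Theorem \ref{th.main} to a
quantitative statement about $G_{\delta}$ sets. In Section
\ref{sec.further} that statement is reduced to the existence of a single
vector field (Theorem \ref{th.field}). Section \ref{sec.aux} contains a
version of Rademacher's theorem that is stable under uniform convergence.
Equation \eqref{1.2} is studied and Theorem \ref{th.cut} is proved in
Section \ref{sec.cut}, which is independent of the rest. Theorem
\ref{th.field} is proved in Section \ref{sec.fixed}, and Theorems
\ref{th.cube} and \ref{th.jac} in Section \ref{sec.last}.

The letter $N$ stands for finite constants, not necessarily the same in
different formulas. We indicate what they depend on when this matters.

\section{Reducing Theorem \ref{th.main} to the case of $G_{\delta}$ sets}
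\label{sec.gdelta}

The ``only if'' part of Theorem \ref{th.main} is classical. We have
$|\Sigma(f)|=0$, and the complement of $\Sigma(f)$ is
$$
\bigcap_{n}\bigcup_{k}\bigcup_{M}
\big\{x:|f(x+y)-f(x)-My|\leq|y|/n\ \text{ whenever }|y|\leq1/k\big\},
$$
where $M$ runs through the matrices with rational entries. The sets in
braces are closed, so $\Sigma(f)$ is a $G_{\delta\sigma}$ set.

In the ``if'' part we may take $m=d$. Call $M$ a \emph{tangent matrix} of
$f$ at $x$ if, for some positive $r_{k}\to0$,
$$
\sup_{|y|\leq1}\big|r_{k}^{-1}(f(x+r_{k}y)-f(x))-My\big|\to0 .
$$

\begin{theorem}
\label{th.gdelta}
Let $E\subset\bR^{d}$ be a $G_{\delta}$ set with $|E|=0$. Then there is
$f:\bR^{d}\to\bR^{d}$ with $\Lip f\leq2$ which is differentiable at every
point outside $E$ and has, at every point of $E$, two tangent matrices
$M'$ and $M''$ with $\|M'-M''\|\geq1/(3d)$.
\end{theorem}

Let us see why this suffices. Let $E=\bigcup_{j\geq1}E_{j}$, where the
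$E_{j}$ are $G_{\delta}$ null sets. Take the corresponding mappings
$f_{j}$, normalized by $f_{j}(0)=0$, and set
$$
f=\sum_{j\geq1}\theta^{j}f_{j},\qquad\theta=1/(14d).
$$
If $x\notin E$, then every term is differentiable at $x$. Since the
Lipschitz constants of the terms are summable, $f$ is differentiable at
$x$ as well.

If $x\in E$, let $j$ be the least index with $x\in E_{j}$, and suppose
that $f$ is differentiable at $x$. Then so is $f_{j}+h$, where
$h=\sum_{i>j}\theta^{i-j}f_{i}$. Every tangent matrix of $f_{j}$ at $x$
lies within $\Lip h$ of $D(f_{j}+h)(x)$. Hence
$$
\frac1{3d}\leq2\Lip h\leq\frac{4\theta}{1-\theta}=\frac{4}{14d-1},
$$
which is false. Thus $\Sigma(f)=E$.

\begin{remark}
Theorem \ref{th.gdelta} also shows that every null set has a field of
tangent hyperplanes, as was proved for $d=2$ in \cite{ACP05}. Enlarge the
set to a $G_{\delta}$ null set $E$ and, for $x\in E$, choose a hyperplane
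$\tau(x)\supset\ker(M'-M'')$. If $\gamma$ is a Lipschitz curve, then
$\gamma$ and $f\circ\gamma$ are differentiable at almost every $t$. At
such $t$ with $\gamma(t)\in E$ we have
$M'\gamma'(t)=(f\circ\gamma)'(t)=M''\gamma'(t)$, so that
$\gamma'(t)\in\tau(\gamma(t))$.
\end{remark}

\section{A further reduction of Theorem \ref{th.main}}
\label{sec.further}

Let $\cX$ be the set of symmetric $d\times d$ matrices $X$ with
$0\leq X\leq I$. Distances between matrices are taken in the operator
norm. In this section we deduce Theorem \ref{th.gdelta} from the following
statement.

\begin{theorem}
\label{th.field}
Let $E\subset\bR^{d}$, $|E|=0$, and $\varepsilon\in(0,1)$. Then there are
an open set $W\supset E$ and a mapping $v:\bR^{d}\to\bR^{d}$,
differentiable at every point and infinitely differentiable in $W$, such
that
$$
|v|\leq\varepsilon,\quad\dist(Dv,\cX)\leq\varepsilon\quad
\text{everywhere in }\bR^{d},\qquad
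\dv v\geq1-\varepsilon\quad\text{in }W .
$$
\end{theorem}

\noindent{\bf 1}. We begin by localizing Theorem \ref{th.field}.

\begin{lemma}
\label{lem.local}
Let $V$ be open, $E\subset V$, $|E|=0$, and $\varepsilon\in(0,1/2]$. Let
$\tau$ be a positive continuous function on $V$. Then there are an open
set $W$ with $E\subset W\subset V$ and a mapping $v:V\to\bR^{d}$,
differentiable at every point of $V$ and infinitely differentiable in $W$,
such that
$$
|v|\leq\tau,\quad\dist(Dv,\cX)\leq\varepsilon\quad\text{in }V,\qquad
\|Dv\|\geq1/(2d)\quad\text{on }E .
$$
\end{lemma}

\begin{proof}
Let $\zeta_{j}\in C_{0}^{\infty}(V)$, $j\geq1$, be a locally finite
partition of unity in $V$. Take $v_{j}$ and $W_{j}$ from Theorem
\ref{th.field} with $\varepsilon_{j}\leq\varepsilon/2$ in place of
$\varepsilon$. We choose $\varepsilon_{j}$ so small that
$\varepsilon_{j}\leq\tau$ on the support of $\zeta_{j}$ and
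$\varepsilon_{j}\sup|D\zeta_{j}|\leq2^{-j-1}\varepsilon$.

Put $v=\sum_{j}\zeta_{j}v_{j}$. Then $|v|\leq\tau$ and
$$
Dv=\sum_{j}\zeta_{j}Dv_{j}+\sum_{j}v_{j}(D\zeta_{j})^{*}.
$$
The first sum is within $\varepsilon/2$ of $\cX$, because $\cX$ is convex,
and on $E$ its trace is at least $1-\varepsilon/2$. The norm of the second
sum and the absolute value of its trace are at most $\varepsilon/2$. Hence
$\dist(Dv,\cX)\leq\varepsilon$ in $V$, and on $E$ we have
$d\|Dv\|\geq\dv v\geq1/2$. Near any point of $E$ only finitely many terms
are present, and all of them are smooth there. This gives $W$.
\end{proof}

\noindent{\bf 2}. Next we describe perturbations that do not increase the
norm of the derivative. For $\|M\|\leq1$ and orthogonal $C$ define
$$
B(M,C)=M+(I-MM^{*})C .
$$
Clearly,
\begin{equation}
\label{3.1}
\|B(M,C)\|\leq2,\qquad
\|B(M_{1},C)-B(M_{2},C)\|\leq3\|M_{1}-M_{2}\| .
\end{equation}

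\begin{lemma}
\label{lem.matrix}
Let $\|M\|\leq1$ and let $C$ be orthogonal.

(i) We have $\|M-B(M,C)X\|\leq1$ for all $X\in\cX$.

(ii) If $M=CS$ with $S\in\cX$, then $|B(M,C)\xi|\geq|\xi|$ for all
$\xi\in\bR^{d}$.
\end{lemma}

\begin{proof}
For unit vectors $\xi$ and $\eta$,
\begin{align*}
\langle(M-&B(M,C)X)\xi,\eta\rangle
=\langle(I-X)\xi,M^{*}\eta\rangle-\langle CX\xi,(I-MM^{*})\eta\rangle\\
&\leq\big(|(I-X)\xi|^{2}+|X\xi|^{2}\big)^{1/2}
\big(|M^{*}\eta|^{2}+|(I-MM^{*})\eta|^{2}\big)^{1/2}.
\end{align*}
The eigenvalues of $X$ and of $MM^{*}$ lie in $[0,1]$. For $s\in[0,1]$ we
have $(1-s)^{2}+s^{2}\leq1$ and $s+(1-s)^{2}\leq1$. So both factors are at
most $1$, which proves (i). In case (ii) we have
$B(M,C)=C(I+S-S^{2})$ and $S-S^{2}\geq0$.
\end{proof}

\noindent{\bf 3}. {\bf Proof of Theorem \ref{th.gdelta}, given Theorem
\ref{th.field}}. Write $E=\bigcap_{k\geq0}G_{k}$ with open $G_{k}$ and
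$G_{0}=\bR^{d}$. Fix orthogonal matrices $C_{0},C_{1},\dots$ such that
every orthogonal matrix is the limit of a subsequence. Put
$$
L_{k}=2-2^{-k},\qquad\varepsilon_{k}=2^{-k-4}.
$$
We construct mappings $f_{k}:\bR^{d}\to\bR^{d}$ and decreasing open sets
$V_{k}$ with these properties: $E\subset V_{k}\subset G_{k}$; the mapping
$f_{k}$ is differentiable at every point and $\|Df_{k}\|\leq L_{k}$; and
$f_{k}\in C^{\infty}(V_{k})$. We start with $f_{0}=0$ and $V_{0}=\bR^{d}$.

Suppose that $f_{j}$ and $V_{j}$ are known for $j\leq k$. Let $R_{j}(x)$
be the supremum of those $r\in[0,2^{-j}]$ for which the open ball of
radius $r$ centered at $x$ lies in $V_{j}$ and
$\|Df_{j}(y)-Df_{j}(z)\|\leq2^{-j}$ for all $y,z$ in this ball. Then
$$
\Lip R_{j}\leq1,\qquad R_{j}>0\quad\text{in }V_{j},\qquad
R_{j}=0\quad\text{outside }V_{j}.
$$
In $V_{k}$ introduce the smooth matrix-valued function
$$
B_{k}=L_{k}B(L_{k}^{-1}Df_{k},C_{k}),\qquad\|B_{k}\|\leq4,
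$$
and let $\beta_{k}=\max_{|\xi|=1}\|\partial_{\xi}B_{k}\|$. Apply Lemma
\ref{lem.local} with $V=V_{k}$, $\varepsilon=\varepsilon_{k}$, and
$$
\tau=\min\big(\varepsilon_{k}(1+\beta_{k})^{-1},\
2^{-k-2}\min_{j\leq k}R_{j}^{2}\big),
$$
and call the resulting objects $v_{k}$ and $W_{k}$. Define
$V_{k+1}=W_{k}\cap G_{k+1}$ and
$$
f_{k+1}=f_{k}-B_{k}v_{k}\quad\text{in }V_{k},\qquad
f_{k+1}=f_{k}\quad\text{outside }V_{k}.
$$
Then $f_{k+1}\in C^{\infty}(V_{k+1})$ and
\begin{equation}
\label{3.2}
|f_{k+1}-f_{k}|\leq2^{-k}R_{j}^{2}\quad\text{in }\bR^{d}
\quad\text{for all }j\leq k .
\end{equation}
If $x\notin V_{k}$, then $R_{k}(y)\leq|y-x|$. So \eqref{3.2} shows that
$f_{k+1}$ is differentiable at $x$ and $Df_{k+1}(x)=Df_{k}(x)$. In $V_{k}$
the mapping $f_{k+1}$ is differentiable and
\begin{equation}
\label{3.3}
\|Df_{k+1}-(Df_{k}-B_{k}Dv_{k})\|\leq\beta_{k}|v_{k}|\leq\varepsilon_{k}.
\end{equation}
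Since $\dist(Dv_{k},\cX)\leq\varepsilon_{k}$, Lemma \ref{lem.matrix} (i)
gives $\|Df_{k+1}\|\leq L_{k}+5\varepsilon_{k}\leq L_{k+1}$. This completes
the induction.

By \eqref{3.2} the $f_{k}$ converge uniformly to a mapping $f$ with
$\Lip f\leq2$, and
\begin{equation}
\label{3.4}
|f-f_{k}|\leq2R_{k}^{2}\quad\text{in }\bR^{d}\quad\text{for all }k .
\end{equation}
If $x\notin E$, then $x\notin V_{k}$ for some $k$, and
$|f(y)-f_{k}(y)|\leq2|y-x|^{2}$ for all $y$. Therefore $f$ is
differentiable at $x$.

Now let $x\in E$. Put $M_{k}=Df_{k}(x)$ and
$r_{k}=R_{k}(x)/2\in(0,2^{-k-1}]$. For $|y|\leq r_{k}$ we have
$R_{k}(x+y)\leq3r_{k}$. By \eqref{3.4} and the definition of $R_{k}$,
$$
|f(x+y)-f(x)-M_{k}y|\leq2^{-k}r_{k}+26r_{k}^{2}\leq14\cdot2^{-k}r_{k}.
$$
Hence every limit point of the sequence $M_{k}$ is a tangent matrix of $f$
at $x$.

Take one such limit point $M$, and write the polar decomposition
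$M/2=CS$ with $C$ orthogonal and $S\in\cX$. Choose a subsequence of
indices along which
$$
C_{k}\to C,\qquad M_{k}\to M',\qquad M_{k+1}\to M'',\qquad Dv_{k}(x)\to Y
$$
for some $M'$, $M''$, and $Y$. Then $\|Y\|\geq1/(2d)$, and \eqref{3.3}
yields
$$
M'-M''=2B(M'/2,C)Y .
$$
If $\|M'-M\|\geq1/3$, then $M$ and $M'$ are the required pair. Otherwise
\eqref{3.1} and Lemma \ref{lem.matrix} (ii) give, for all $\xi$,
$$
|2B(M'/2,C)\xi|\geq(2-3\|M'-M\|)|\xi|\geq|\xi| .
$$
In that case $\|M'-M''\|\geq\|Y\|\geq1/(2d)$, and $M'$ and $M''$ are the
required pair. \qed

\section{An auxiliary form of Rademacher's theorem}
\label{sec.aux}

Let $\cL$ be the set of periodic mappings $g:\bR^{d}\to\bR^{d}$ with
$\Lip g\leq2$, endowed with the uniform metric. We need to enclose
$\Sigma(g)$ in a small open set that depends on $g$ in a lower
semicontinuous way. The square function used below is an elementary
relative of the one in Dorronsoro's theorem \cite{Do}.

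\begin{lemma}
\label{lem.rad}
For every $\mu>0$ one can assign to each $g\in\cL$ a periodic set
$U(g)\subset\bR^{d}$ in such a way that

(i) $\Sigma(g)\subset U(g)$ and $|U(g)\cap Q|\leq\mu$;

(ii) the set $\{(g,x):x\in U(g)\}$ is open in $\cL\times\bR^{d}$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of points having at least one dyadic rational
coordinate. It is a periodic null set. Call a function
$\Psi:\cL\times\bR^{d}\to[0,\infty]$ \emph{admissible} if it is periodic
and Borel in $x$, is lower semicontinuous at every point $(g,x)$ with
$x\notin Z$, and satisfies
$$
\sup_{g\in\cL}\int_{Q}\Psi(g,x)\,dx<\infty .
$$
We introduce two countable families of admissible functions. Set
$$
g_{k,x}(y)=2^{k}\big(g(x+2^{-k}y)-g(x)\big),\qquad k=0,1,\dots
$$

For $y,z\in\bQ^{d}$ let
$$
S_{y,z}(g,x)=\sum_{k\geq0}|g_{k,x}(y+z)-g_{k,x}(y)-g_{k,x}(z)|^{2}.
$$
This is a sum of nonnegative continuous functions of $(g,x)$, so it is
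lower semicontinuous. By Parseval's identity,
$$
\int_{Q}S_{y,z}(g,x)\,dx=\sum_{n\in\bZ^{d}}|\hat g(n)|^{2}\sum_{k\geq0}
4^{k}\big|e^{2\pi i2^{-k}\langle n,y\rangle}-1\big|^{2}
\big|e^{2\pi i2^{-k}\langle n,z\rangle}-1\big|^{2}.
$$
The inner sum is at most
$N\sum_{k}4^{k}\min(2^{-k}|n|,1)^{4}\leq N|n|^{2}$, where $N=N(y,z)$.
Hence the integral is at most $N\int_{Q}\|Dg\|^{2}dx$, and $S_{y,z}$ is
admissible.

Next, let $e_{1},\dots,e_{d}$ be the standard basis. For
$i,j\in\{1,\dots,d\}$ let $\theta\in[0,1)$ be the fractional part of
$2^{k}x_{i}$, and put
\begin{equation}
\label{4.1}
m_{k}^{ij}(g,x)=\big\langle g_{k,x}((1-\theta)e_{i})
-g_{k,x}(-\theta e_{i}),e_{j}\big\rangle .
\end{equation}
With the other coordinates frozen, this is the mean value of the
derivative of $\langle g,e_{j}\rangle$ in $x_{i}$ over the dyadic interval
of length $2^{-k}$ containing $x_{i}$. So, as a function of
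$x_{i}\in[0,1)$, the sequence $m_{k}^{ij}$ is a martingale bounded by $2$.
Each $m_{k}^{ij}$ is continuous at the points $(g,x)$ with $x\notin Z$.

For rational $\alpha<\beta$ let $T^{ij}_{\alpha,\beta}(g,x)$ be the
supremum of those $n\geq0$ for which there are indices
$k_{1}<l_{1}<\dots<k_{n}<l_{n}$ with
$$
m^{ij}_{k_{s}}(g,x)<\alpha,\qquad m^{ij}_{l_{s}}(g,x)>\beta,\qquad
s=1,\dots,n .
$$
These inequalities are strict and finite in number, so
$T^{ij}_{\alpha,\beta}$ is lower semicontinuous at $(g,x)$ if $x\notin Z$.
By Doob's upcrossing inequality its integral over $Q$ is at most
$(2+|\alpha|)/(\beta-\alpha)$. Thus it is admissible.

We claim that $g$ is differentiable at $x$ if all the numbers
$S_{y,z}(g,x)$ and $T^{ij}_{\alpha,\beta}(g,x)$ are finite. The mappings
$g_{k,x}$ vanish at the origin and have Lipschitz constant at most $2$.
Let $\ell$ be a locally uniform limit of a subsequence of them. Since the
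series $S_{y,z}(g,x)$ converge, $\ell$ is additive on $\bQ^{d}$. Being
continuous, it is linear. By \eqref{4.1},
$m_{k}^{ij}(g,x)\to\langle\ell(e_{i}),e_{j}\rangle$ along the subsequence.
Since the numbers of upcrossings are finite, the whole sequence
$m_{k}^{ij}(g,x)$ converges. So $\ell$ does not depend on the subsequence,
and $g_{k,x}\to\ell$ locally uniformly. This proves the claim.

Arrange the two families in one sequence $\Psi_{1},\Psi_{2},\dots$ By
Chebyshev's inequality there are finite $t_{n}$ such that
$$
|\{x\in Q:\Psi_{n}(g,x)>t_{n}\}|\leq2^{-n-1}\mu\quad\text{for all }g\in\cL .
$$
Take an open periodic set $U_{0}\supset Z$ with $|U_{0}\cap Q|\leq\mu/2$,
and define
$$
U(g)=U_{0}\cup\bigcup_{n}\{x:\Psi_{n}(g,x)>t_{n}\}.
$$
Then (i) holds by the claim. Property (ii) holds because $U_{0}$ is open
and the $\Psi_{n}$ are lower semicontinuous at all $(g,x)$ with
$x\notin U_{0}$.
\end{proof}

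\section{The cut-off equation}
\label{sec.cut}

Fix $\kappa\in(0,1)$ and a smooth periodic function $f$ with
$0\leq f\leq1$. For symmetric $M$ put
$$
P(M)=\lambda_{1}(M)+\kappa\tr M=\min_{|\xi|=1}\tr\big((\xi\xi^{*}+\kappa I)M\big).
$$
Equation \eqref{1.2} then reads
\begin{equation}
\label{5.1}
\min\big(\Delta u-f,\ P(D^{2}u)\big)=u\quad\text{in }\bR^{d}.
\end{equation}
This is a Bellman equation. Its left-hand side is the minimum of
expressions $\tr(aD^{2}u)-f^{a}$, where the matrices $a$ are constant,
$\kappa I\leq a\leq2I$, and $f^{a}$ is $f$ or $0$.

By standard theory \eqref{5.1} has a periodic solution
$u\in C^{2}(\bR^{d})$. Indeed, the constants $-1$ and $0$ are a subsolution
and a supersolution. The comparison principle and Perron's method
\cite[Sections 3 and 4]{CIL} give a periodic viscosity solution with
$-1\leq u\leq0$, and comparison with its translates shows that it is
Lipschitz. The operator is uniformly elliptic, concave in $D^{2}u$, and
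Lipschitz in $x$ uniformly in $D^{2}u$. For such operators, viscosity
solutions with H\"older right-hand side belong to $C^{2,\alpha}$, by the
Evans--Krylov theorem and Caffarelli's Schauder estimate
\cite[Theorems 6.6 and 8.1]{CC}. We use this regularity only
qualitatively. Put
$$
\sigma=\max|u|=-\min u .
$$

\begin{lemma}
\label{lem.abp}
We have $\sigma\leq N_{0}\|f\|_{L_{d}(Q)}$, where $N_{0}$ depends only on
$\kappa$ and $d$.
\end{lemma}

\begin{proof}
We may assume that $u(x_{0})=-\sigma<0$. By \eqref{5.1} there is a Borel
matrix-valued function $a$ with $\kappa I\leq a\leq2I$ and
$\tr(aD^{2}u)\leq f+u$. Consider
$$
w=u+\frac{\sigma}{2}+\frac{\sigma}{8d}|x-x_{0}|^{2}.
$$
The open set $\{w<0\}$ lies in the ball $B$ of radius $2\sqrt d$ centered
at $x_{0}$. In this set $u<-\sigma/2$, so that
$$
\tr(aD^{2}w)\leq f+u+\sigma/2\leq f .
$$
The Aleksandrov estimate \cite[Theorem 9.1]{GT} gives
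$\sigma/2=-w(x_{0})\leq N\|f\|_{L_{d}(B)}$ with $N=N(\kappa,d)$. It remains
to use the periodicity of $f$.
\end{proof}

The next lemma is where we use Krylov's argument from \cite{Kr}. The
derivatives of $f$ do not enter the bounds.

\begin{lemma}
\label{lem.hess}
With $K=1+(d-1)(\sigma+\kappa)$ we have, everywhere in $\bR^{d}$,
$$
-(\sigma+\kappa dK)I\leq D^{2}u\leq KI,\qquad\Delta u\geq f-\sigma,\qquad
|Du|^{2}\leq2K\sigma .
$$
\end{lemma}

\begin{proof}
Equation \eqref{5.1} implies that everywhere
\begin{equation}
\label{5.2}
\Delta u-f\geq u\geq-\sigma,\qquad P(D^{2}u)\geq u\geq-\sigma .
\end{equation}
At a point where $\Delta u-f=u$ we have $\Delta u\leq1$. By \eqref{5.2},
at such a point $\lambda_{1}(D^{2}u)\geq-\sigma-\kappa$, and therefore
$$
\lambda_{d}(D^{2}u)\leq\Delta u-(d-1)\lambda_{1}(D^{2}u)\leq K .
$$
It follows that
\begin{equation}
\label{5.3}
P(D^{2}u)=u\quad\text{on the set}\quad\Gamma=\{\lambda_{d}(D^{2}u)>K\}.
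\end{equation}

Suppose that $\Gamma$ is not empty. Then $\max\partial_{e}^{2}u>K$ for some
unit vector $e$. The second differences
$$
w_{h}(x)=h^{-2}\big(u(x+he)-2u(x)+u(x-he)\big)
$$
are periodic, belong to $C^{2}$, and converge to $\partial_{e}^{2}u$
uniformly as $h\downarrow0$. So for small $h$ any maximum point $x$ of
$w_{h}$ belongs to $\Gamma$ and satisfies $w_{h}(x)>0$. Fix such $h$ and
$x$. By \eqref{5.3} there is a constant matrix $a=\xi\xi^{*}+\kappa I$,
$|\xi|=1$, with
$$
\tr(aD^{2}u(x))=u(x).
$$
At the two neighboring points, \eqref{5.2} gives
$$
\tr(aD^{2}u(x\pm he))\geq P(D^{2}u(x\pm he))\geq u(x\pm he).
$$
Hence $\tr(aD^{2}w_{h}(x))\geq w_{h}(x)>0$, which is impossible at a
maximum point. Thus $D^{2}u\leq KI$.

Now \eqref{5.2} yields
$\lambda_{1}(D^{2}u)\geq-\sigma-\kappa\Delta u\geq-\sigma-\kappa dK$. It
also contains the bound for $\Delta u$. Finally, by Taylor's formula,
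$$
-\sigma\leq u\big(x-K^{-1}Du(x)\big)\leq u(x)-\frac{|Du(x)|^{2}}{2K}
\leq-\frac{|Du(x)|^{2}}{2K}.\qedhere
$$
\end{proof}

{\bf Proof of Theorem \ref{th.cut}}. First choose
$\kappa=\kappa(\varepsilon,d)\in(0,\varepsilon)$ so small that, with
$K'=1+2d\kappa$,
$$
K'\leq1+\varepsilon,\qquad\kappa(1+dK')\leq\varepsilon,\qquad
2K'\kappa\leq\varepsilon^{2}.
$$
Then choose $\mu\in(0,1)$ with $N_{0}\mu^{1/d}\leq\kappa$.

Let $f_{n}$ be the standard mollifications of $1_{A}$, and let $u_{n}$ be
the corresponding solutions of \eqref{5.1}. Since
$\|f_{n}\|_{L_{d}(Q)}\leq\mu^{1/d}$, Lemma \ref{lem.abp} gives
$|u_{n}|\leq\kappa$. By Lemma \ref{lem.hess},
$$
|Du_{n}|\leq\varepsilon,\qquad
-\varepsilon I\leq D^{2}u_{n}\leq(1+\varepsilon)I,\qquad
\Delta u_{n}\geq f_{n}-\varepsilon .
$$
A subsequence of $u_{n}$ converges in $C^{1}$, and its second derivatives
converge weakly$^{*}$ in $L_{\infty}$. All the inequalities pass to the
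limit, which is the required function. \qed

\section{Proof of Theorem \ref{th.field}}
\label{sec.fixed}

The gradient of the function in Theorem \ref{th.cut} may fail to be
differentiable on a null set. One could add that set to $A$, but then the
function changes and a new exceptional set appears. We therefore look for
a mapping whose exceptional set is already contained in the set where its
divergence is large.

We use the Kakutani--Fan--Glicksberg theorem \cite{Fa,Gl} in the following
form. Let $\cK$ be a nonempty compact convex subset of a Banach space. Let
$\Phi$ assign to each $g\in\cK$ a nonempty convex set $\Phi(g)\subset\cK$,
and suppose that the graph of $\Phi$ is closed. Then $g\in\Phi(g)$ for some
$g\in\cK$.

Put $\delta=\varepsilon/(3d)$ and take $\mu=\mu(\delta,d)$ from Theorem
\ref{th.cut}. Let $\cX_{\delta}$ be the set of symmetric matrices with
eigenvalues in $[-\delta,1+\delta]$. It is compact and convex, and each of
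its elements is within $\delta$ of $\cX$. Define
$$
\cK=\{g\in\cL:|g|\leq\delta,\ Dg\in\cX_{\delta}\text{ (a.e.)}\}.
$$
This set is convex, contains $0$, and is compact in the uniform metric.

Since $E+\bZ^{d}$ is a null set, it lies in an open periodic set $U_{1}$
with $|U_{1}\cap Q|\leq\mu/2$. Take $U(g)$ from Lemma \ref{lem.rad} with
$\mu/2$ in place of $\mu$. For $g\in\cK$ set
$$
W(g)=U_{1}\cup U(g),\qquad
\Phi(g)=\{h\in\cK:\dv h\geq1-\delta\text{ in }W(g)\text{ (a.e.)}\}.
$$
The set $\Phi(g)$ is convex. It is nonempty because it contains $Du$,
where $u$ is the function from Theorem \ref{th.cut} for $A=W(g)$.

To check that the graph is closed, let $g_{n}\to g$, $h_{n}\to h$, and
$h_{n}\in\Phi(g_{n})$. Take a nonnegative
$\psi\in C_{0}^{\infty}(W(g))$. By Lemma \ref{lem.rad} (ii) and
compactness, the support of $\psi$ lies in $W(g_{n})$ for all large $n$.
Hence
$$
-\int\langle h,D\psi\rangle\,dx
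=-\lim_{n\to\infty}\int\langle h_{n},D\psi\rangle\,dx
\geq(1-\delta)\int\psi\,dx,
$$
so that $h\in\Phi(g)$.

Fix $g\in\Phi(g)$ and put $W=W(g)$. Then $W$ is open and contains $E$.
Moreover,
\begin{equation}
\label{6.1}
\Sigma(g)\subset W,\qquad\dv g\geq1-\delta\quad\text{in }W\text{ (a.e.)}.
\end{equation}
At a point $x\notin W$ the matrix $Dg(x)$ is the limit of the averages of
$Dg$ over small balls centered at $x$. Hence it belongs to $\cX_{\delta}$.

It remains to smooth $g$ inside $W$. Choose a nonnegative
$r\in C^{\infty}(\bR^{d})$ with
$$
\{r>0\}=W,\qquad|Dr|\leq\delta,\qquad\|D^{2}r\|\leq1 .
$$
A sum of bump functions with sufficiently small coefficients will do. Take
a nonnegative $\zeta\in C_{0}^{\infty}(\bR^{d})$ with unit integral and
support in the unit ball, and define
$$
v(x)=\int g(x+r(x)y)\zeta(y)\,dy .
$$
Then $|v|\leq\delta$ and $|v-g|\leq2r$.

If $x\notin W$, then $r(x)=0$ and $Dr(x)=0$, so that
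$|v(x')-g(x')|\leq|x'-x|^{2}$ for all $x'$. By \eqref{6.1}, $v$ is
differentiable at $x$, and $Dv(x)=Dg(x)\in\cX_{\delta}$.

In $W$ the change of variables $z=x+r(x)y$ shows that $v$ is infinitely
differentiable. By dominated convergence,
$$
Dv(x)=\int Dg(x+r(x)y)\big(I+y\,(Dr(x))^{*}\big)\zeta(y)\,dy .
$$
Thus $Dv(x)$ is within $2\delta$ of the matrix
$X=\int Dg(x+r(x)y)\zeta(y)\,dy$, which belongs to $\cX_{\delta}$. Since
$|Dr|\leq\delta<1$ and $r=0$ outside $W$, the ball of radius $r(x)$
centered at $x$ lies in $W$. So $\tr X\geq1-\delta$ by \eqref{6.1}.
Therefore, in $W$,
$$
\dist(Dv,\cX)\leq3\delta\leq\varepsilon,\qquad
\dv v\geq1-(1+2d)\delta\geq1-\varepsilon .
$$
This proves Theorem \ref{th.field}, and with it Theorems \ref{th.gdelta}
and \ref{th.main}. \qed

\section{Proof of Theorems \ref{th.cube} and \ref{th.jac}}
\label{sec.last}

{\bf Proof of Theorem \ref{th.cube}}. We start with (ii). The contact set
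argument below is the one familiar from the proof of the Aleksandrov
estimate (cf. \cite[Chapter 3]{CC}).

Choose $\varepsilon\in(0,1/(6d))$ so small that
$$
\Lambda:=1+2d\varepsilon\leq(1+\eta)(1-6d\varepsilon),
$$
and take $\mu=\mu(\varepsilon,d)$ from Theorem \ref{th.cut}. There is a
compact set $F\subset E$ with $|F|>1-\mu$. Let $G=(0,1)^{d}\setminus F$,
and let $u$ be the function from Theorem \ref{th.cut} for $A=G+\bZ^{d}$.
The function $w=|x|^{2}/2-2du$ satisfies
$$
D^{2}w\leq\Lambda I\quad\text{in }\bR^{d}\text{ (a.e.)},\qquad
\Delta w\leq-d(1-2\varepsilon)<0\quad\text{in }G\text{ (a.e.)}.
$$
Let $\Gamma$ be the set of those $x$ for which
$w(z)\geq w(x)+\langle Dw(x),z-x\rangle$ for all $z\in\bR^{d}$.

We first show that $Dw$ has Lipschitz constant at most $\Lambda$ on
$\Gamma$. Let $x,y\in\Gamma$, $p=Dw(x)$, and $q=Dw(y)$. For all $z$,
$$
w(x)+\langle p,z-x\rangle\leq w(z)\leq
w(y)+\langle q,z-y\rangle+\Lambda|z-y|^{2}/2 .
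$$
Taking $z=y+(p-q)/\Lambda$ we find
$$
w(x)+\langle p,y-x\rangle+|p-q|^{2}/(2\Lambda)\leq w(y).
$$
Adding the same inequality with $x$ and $y$ interchanged, we get
$|p-q|^{2}\leq\Lambda\langle p-q,x-y\rangle$. This proves the assertion.

Now let $p\in Q':=[3d\varepsilon,1-3d\varepsilon]^{d}$, and let $x$
minimize $w(x)-\langle p,x\rangle$ over $\bR^{d}$. Then $x\in\Gamma$ and
$p=Dw(x)=x-2dDu(x)$. Hence $|x-p|\leq2d\varepsilon$ and $x\in(0,1)^{d}$. A
strictly superharmonic function has no local minimum, so $x$ is not in the
open set $G$. Thus $x\in F$, and we have shown that
$Dw(\Gamma\cap F)\supset Q'$.

By Kirszbraun's theorem the restriction of $Dw$ to $\Gamma$ extends to
$\bR^{d}$ with the same Lipschitz constant. Compose this extension with the
nearest point projection onto $Q'$, and then with the homothety that takes
$Q'$ onto $Q$. The result is the mapping $T$ required in (ii).

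To prove (i), take $\mu$ from (ii) with $\eta=1$, and fix $R=R(d)$ with
$\exp(-4^{-d}R)<\mu$. Let $K\subset E$ be compact with $|K|\geq|E|/2$.
Since the assertion is invariant under dilations, we may assume that
$|K|=R$.

Split the cubes $z+Q$, $z\in\bZ^{d}$, into $2^{d}$ classes according to the
residue of $z$ modulo $2$. In one of the classes there are cubes
$z_{1}+Q,\dots,z_{n}+Q$ such that the sets $K_{j}=(K-z_{j})\cap Q$ satisfy
$\sum_{j}|K_{j}|\geq2^{-d}R$. Let $y_{1},\dots,y_{n}$ be independent and
uniformly distributed in $[-1,1]^{d}$. A given point of $Q$ belongs to
$K_{j}+y_{j}$ with probability $2^{-d}|K_{j}|$. So the expected measure of
$Q\setminus\bigcup_{j}(K_{j}+y_{j})$ is
$$
\prod_{j}(1-2^{-d}|K_{j}|)\leq\exp(-4^{-d}R)<\mu .
$$
Fix $y_{1},\dots,y_{n}$ for which this measure is less than $\mu$. By (ii)
there is $T_{0}:\bR^{d}\to Q$ with $\Lip T_{0}\leq2$ that maps
$\bigcup_{j}(K_{j}+y_{j})$ onto $Q$.

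Define $\varphi(x)=x-z_{j}+y_{j}$ for $x\in z_{j}+K_{j}$. These sets are at
distance at least $1$ from one another, and $\varphi$ takes values in
$[-1,2]^{d}$. Hence $\Lip\varphi\leq3\sqrt d$, and we extend $\varphi$ to
$\bR^{d}$ with the same bound. The mapping
$T=(6\sqrt d)^{-1}T_{0}\circ\varphi$ has $\Lip T\leq1$ and takes $E$ onto a
cube of volume $(6\sqrt d)^{-d}$. Since $|E|\leq2R$, assertion (i) holds
with $c=(6\sqrt d)^{-d}/(2R)$. \qed

\medskip

{\bf Proof of Theorem \ref{th.jac}}. As in the planar case \cite{FK}, we
solve a smooth problem and then stretch the small set on which the
inequality fails. We use two classical facts about the smooth problem.

(a) (Dacorogna and Moser \cite{DM}.) If $g\in C^{\infty}(\bar\Omega)$ is
positive and $\int_{\Omega}g\,dx=|\Omega|$, then there is a
$C^{1}$ diffeomorphism $\chi$ of $\bar\Omega$ with $\det D\chi=g$ and
$\chi(x)=x$ on $\partial\Omega$.

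(b) (Moser \cite{Mo}.) Let $g$ and $g'$ be smooth and positive, have the
same integral, and coincide outside a compact subset of a connected open
set $\Omega'\subset\Omega$. Then there is a smooth diffeomorphism $\psi$,
equal to the identity outside $\Omega'$, with
$(g\circ\psi)\det D\psi=g'$.

Put $R=1+\|f\|_{L_{\infty}}$. For a compact $K\subset\Omega$ let
$\tilde f=f$ on $K$ and $\tilde f=R$ on $\bR^{d}\setminus K$. Choose $K$ and
$\delta\in(0,1)$ so that $\int_{\Omega}(\tilde f+2\delta)\,dx<|\Omega|$.
Fix a nonnegative $\theta\in C_{0}^{\infty}(\Omega)$ with unit integral.
Let $\tilde f_{n}$ be the standard mollifications of $\tilde f$, and set
$$
g_{n}=\tilde f_{n}+2\delta+c_{n}\theta,\qquad
A_{n}=\{x\in\Omega:g_{n}(x)<f(x)+\delta\},
$$
where the constants $c_{n}$ are determined by
$\int_{\Omega}g_{n}\,dx=|\Omega|$.

There are $n_{0}$, $N$, and a compact set $K'\subset\Omega$ such that for
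all $n\geq n_{0}$ we have $c_{n}\geq0$, $2\delta\leq g_{n}\leq N$, and
$g_{n}=R+2\delta$ outside $K'$. Up to a null set, $A_{n}\subset K'$. Also
$|A_{n}|\to0$, because $\tilde f_{n}\to\tilde f\geq f$ in $L_{1}(\Omega)$.

Take a connected open set $\Omega'\supset K'$ with
$\bar\Omega'\subset\Omega$. Let $\chi$ be given by (a) for $g_{n_{0}}$, and
let $\psi_{n}$ be given by (b) for $g=g_{n_{0}}$ and $g'=g_{n}$. Then
$\chi_{n}=\chi\circ\psi_{n}$ satisfies $\det D\chi_{n}=g_{n}$ and is the
identity on $\partial\Omega$. The sets $A_{n}'=\chi_{n}(A_{n}\cap K')$ lie
in the fixed compact set $\chi(\bar\Omega')\subset\Omega$, and
$|A'_{n}|\leq N|A_{n}|\to0$.

Fix $\zeta\in C_{0}^{\infty}(\Omega)$ with $0\leq\zeta\leq1$ and $\zeta=1$
near $\chi(\bar\Omega')$, and put $t=2dR/\delta$. Given
$\varepsilon\in(0,1/2)$, take $n$ so large that
$|A_{n}'|\leq\mu(\varepsilon,d)$. Let $u$ be the function from Theorem
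\ref{th.cut} for $A=A_{n}'+\bZ^{d}$, and define
$$
S(x)=x+tD(\zeta u)(x).
$$
The matrix $DS$ is symmetric and bounded. By \eqref{1.1} and the bounds for
$u$ and $Du$, almost everywhere
$$
DS\geq(1-N_{1}\varepsilon)I\quad\text{in }\bR^{d},\qquad
\lambda_{d}(DS)\geq1+t/(2d)\geq R/\delta\quad\text{in }A_{n}',
$$
where $N_{1}$ depends only on $t$ and $\zeta$.

Fix $\varepsilon$ so small that $N_{1}\varepsilon<1$ and
$(1-N_{1}\varepsilon)^{d}\geq R/(R+\delta)$, and note that
$R/(R+\delta)>1/2$. Then $S$ is the gradient of a uniformly convex
$C^{1,1}$ function, so it is a bi-Lipschitz homeomorphism of $\bR^{d}$. It
is the identity outside $\Omega$, and therefore maps $\bar\Omega$ onto
itself.

The mapping $\phi=S\circ\chi_{n}$ is a bi-Lipschitz homeomorphism of
$\bar\Omega$ and is the identity on $\partial\Omega$. Almost everywhere in
$\Omega\setminus A_{n}$ we have
$$
\det D\phi\geq\frac{R}{R+\delta}\,(f+\delta)\geq f,
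$$
and almost everywhere in $A_{n}$ we have
$$
\det D\phi\geq\frac12\cdot\frac R\delta\cdot2\delta=R\geq f .
$$
This completes the proof. \qed

\end{document}
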